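# Generic homoclinic orbits of smooth symplectic maps: existence in higher dimensions and density on surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $1\le r\le\infty$. We prove that every hyperbolic periodic point of a $C^r$-generic symplectomorphism of $\mathbb{CP}^n$ has a transverse homoclinic point. The same holds on a larger class of monotone manifolds, and for generic time-periodic Hamiltonians. It follows from a quantitative connecting lemma: in explicit one-parameter families, a homoclinic orbit exists for almost every parameter. On every closed oriented surface we prove that, $C^r$-generically, the transverse homoclinic points of each hyperbolic periodic point are dense in the closure of its stable and unstable manifolds.

## 1. Introduction

Let $(M^{2n},\omega)$ be a closed connected symplectic manifold, and let $\mathrm{Symp}^r(M)$ be its group of $C^r$ symplectomorphisms, with the $C^r$ topology. Let $p$ be a hyperbolic periodic point with orbit $O$. A *homoclinic point of $p$* is a point of $W^s(p)\cap W^u(p)\setminus\{p\}$. A *homoclinic point of $O$* is a point of $W^s(O)\cap W^u(O)\setminus O$. Poincaré conjectured that, generically, homoclinic points exist and are dense in the invariant manifolds.

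### Previous results

For $r=1$, generic existence and density were proved by Takens [Ta] and Xia [X1]. Their local perturbation methods are specific to the $C^1$ topology.

For $r\ge2$ on surfaces, generic existence was proved by Robinson and Pixton on the sphere [R2, Pi], and by Oliveira on the torus and in certain isotopy classes in higher genus [Ol]. Xia [X3] treated maps isotopic to the identity and time-periodic Hamiltonians. The best result is due to Le Calvez and Sambarino [LS], who proved generic existence on every closed oriented surface and in every isotopy class. These results do not give density, a problem discussed in [Fr, §6] and [X2, §10].

For $r\ge2$ and $\dim M\ge4$, generic existence is known near certain partially hyperbolic maps with two-dimensional centre [Zh]. There are also variational existence theorems for special Hamiltonians, such as [CS], and smooth closing lemmas near invariant Lagrangians [CST]. To my knowledge, generic existence of homoclinic points for $r\ge 2$ was not known on any closed manifold of dimension at least four.

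### New results

Let
$$\Lambda_0=\Big\{\sum_i c_iT^{\lambda_i}:\ c_i\in\mathbb F_2,\ 0\le\lambda_i\to\infty\Big\}$$
be the Novikov ring, with fraction field $\Lambda$. In the quantum product $*$ on $H^*(M;\Lambda)$, a sphere of class $A$ has weight $T^{\omega(A)}$.

**Condition (Q).** We have $[\omega]=\lambda c_1$ on $\pi_2(M)$ for some $\lambda>0$. The class $c_1\in H^2(M;\mathbb Z)$ is divisible by an integer $N\ge2$. Finally, there is a relation
$$\sum_i a_i*b_i=T^E\cdot1,\qquad a_i\in H^*(M;\Lambda_0),\quad b_i\in H^{j_i}(M;\mathbb F_2),\quad j_i\not\equiv0 \pmod{2N}.\tag{1}$$

The following manifolds satisfy (Q).

* The space $\mathbb{CP}^n$. Here $N=n+1$, and the hyperplane class $b$ satisfies $b^n*b=T^E$, where $E$ is the area of a line.
* Every complex Grassmannian $\mathrm{Gr}(k,m)$, $0<k<m$. Here $N=m$, and the top Chern classes of the tautological and quotient bundles have quantum product $T^E$.
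* The products $S^2\times\Sigma_g$ with $g\geq1$, $\mathbb{CP}^n\times\mathbb T^{2m}$, and the monotone $(S^2)^n$, by the Künneth formula.

**Theorem A.** *Let $M$ satisfy (Q) and let $1\le r\le\infty$. For a residual set of $f\in\mathrm{Symp}^r(M)$, every hyperbolic periodic point has a transverse homoclinic point. The same holds for a residual set in $\mathrm{Ham}(M)$ with the $C^\infty$ topology, and for the time-one maps of a residual set of Hamiltonians in $C^{r+1}(M\times S^1)$.*

**Corollary B.** *If $M$ satisfies (Q), then all maps in a $C^\infty$-open and dense subset of $\mathrm{Ham}(M)$ have positive topological entropy.*

These statements extend Theorems 1.1 and 1.2 and Corollary 1.3 of [X3] to manifolds of every even dimension. They follow from a connecting lemma that needs no genericity assumption. Throughout, $h_t$ denotes the Hamiltonian flow of a function $H$.

**Theorem C.** *Let $M$ satisfy (Q), and let $O$ be a hyperbolic periodic orbit of $f\in\mathrm{Symp}^\infty(M)$. Let $H\ge0$ be a smooth function vanishing near $O$, such that $O$ is the only $f$-orbit contained in $\{H=0\}$. Put $f_t=f\circ h_t$ and*
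$$m(t)=\inf\Big\{\sum_{j\in\mathbb Z}H(f_t^jz):\ z\text{ is a homoclinic point of }O\text{ for }f_t\Big\},\qquad\inf\emptyset=\infty .$$
*Then for every $W>0$,*
$$\mathrm{Leb}\{t\in\mathbb R:\ m(t)>W\}\le 3E/W .$$
*In particular, $O$ has a homoclinic point for $f_t$ for almost every $t$.*

On surfaces we strengthen the conclusion of [X3, Theorem 1.1] and [LS] from existence to density.

**Theorem D.** *Let $S$ be any closed connected surface with an area form, and let $1\le r\le\infty$. For a residual set of $f\in\mathrm{Symp}^r(S)$, every hyperbolic periodic point $p$ satisfies*
$$\overline{\{\text{transverse homoclinic points of }p\}}=\overline{W^u(p)}=\overline{W^s(p)} .$$

The closures in Theorem D are taken in $S$. We do not prove the stronger statement that every arc of $W^u(p)$ contains a homoclinic point [X2, Conjecture 2]. Nor do we prove Theorem A without (Q).

**Sources of the ideas.** Ginzburg and Gürel [GG] used the quantum action on filtered Floer homology to study hyperbolic fixed points. The measure estimate in Theorem C is in the spirit of Struwe's monotonicity trick [St], which Bernard [Be] applied to homoclinic orbits. The use of nonnegative perturbations together with spectral invariants comes from the closing lemmas of Irie and Asaoka–Irie [AI].

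## 2. Two standard lemmas

Let $\mathcal X$ be one of the spaces $\mathrm{Symp}^r(M)$, $\mathrm{Ham}(M)$, $C^{r+1}(M\times S^1)$. In the last case, dynamical terms refer to the time-one map. Smooth elements are dense in $\mathcal X$; for $\mathrm{Symp}^r$ this is Zehnder's theorem [Ze].

For smooth $f$, every family $f\circ h_t$ is realized by a continuous path in $\mathcal X$. To see this for Hamiltonians, fix a function $\rho\ge0$ in $C_c^\infty(0,1)$ with integral $1$. If $F_\theta$ has flow $\phi^\theta$ and $\phi^1=f$, then $F_\theta+t\rho(\theta)H\circ(\phi^\theta)^{-1}$ has time-one map $f\circ h_t$.

Let $\widetilde{\mathcal X}$ be the space of pairs $(f,p)$ with $f\in\mathcal X$ and $p$ a hyperbolic periodic point of $f$. We topologize it as a disjoint union over the periods.

**Lemma 1.** *If $\mathcal U\subset\widetilde{\mathcal X}$ is open and dense, then for a residual set of $f$ all pairs $(f,p)$ lie in $\mathcal U$.*

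*Proof.* By the implicit function theorem, $\widetilde{\mathcal X}\to\mathcal X$ is a local homeomorphism. Its domain is second countable. So the image of a closed nowhere dense set is meagre. ∎

For $p',p''\in O$, write $p'\to p''$ if $W^u(p')$ and $W^s(p'')$ meet transversally at a point outside $O$.

**Lemma 2.**

(a) *The relation $\to$ is transitive and symmetric. If $O$ has a transverse homoclinic point, then so does each $p\in O$.*

(b) *Let $z$ be a homoclinic point of $O$ for a smooth $f$. There is a function $H$, vanishing near $O$, such that $z$ is a transverse homoclinic point of $O$ for $f\circ h_t$ for all small $t\ne0$.*

*Proof.* (a) Transitivity follows from the inclination lemma. If $p'\to f^j(p')$, then applying $f^j$ repeatedly gives a cycle $p'\to f^j(p')\to\dots\to p'$. Both remaining claims follow.

(b) Take a Darboux ball centred at $z$ that contains no other point of the closure of the orbit of $z$. Let $H$ be supported in this ball and be a positive definite quadratic form near $z$. The perturbation preserves the germ of $W^u$ at $z$, and replaces the germ of $W^s$ by its image under $h_t^{-1}$. Both tangent spaces are Lagrangian. A path of Lagrangian subspaces generated by a definite quadratic form is transverse to any fixed Lagrangian subspace except at isolated times. ∎

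## 3. The connecting lemma in higher dimensions

### 3.1. Floer-theoretic background

We use fixed point Floer theory on a spherically monotone manifold. See [Fl, DS, HS, S1] for the complex, [PSS, S1] for the quantum action, [GG, §2] for its filtered form in the Hamiltonian case, and [S2, §2] for the grading.

Fix a symplectomorphism $\phi$ and an integer $k\geq1$. A *twisted loop* is a map $x:\mathbb R\to M$ with $\phi(x(\theta+k))=x(\theta)$. Hamiltonians and compatible almost complex structures are required to satisfy $G_{\theta+k}=G_\theta\circ\phi$ and $J_{\theta+k}=\phi^*J_\theta$. Our convention is $\iota_{X_G}\omega=-dG$.

An *orbit of $G$* is a twisted loop that is a trajectory of $X_G$. The map $x\mapsto x(0)$ identifies orbits with fixed points of $\phi\circ\psi_G^k$, where $\psi_G^\theta$ is the flow of $G$.

Fix a smooth nondecreasing function $\beta$, equal to $0$ for $s\le0$ and to $1$ for $s\ge1$. Given $G^-\ge G^+$, put $G^s=(1-\beta(s))G^-+\beta(s)G^+$. Let $J^s$ be independent of $s$ for $s\le0$ and for $s\ge1$. Consider paths $u(s,\cdot)$ of twisted loops that solve
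$$\partial_su+J^s_\theta\big(\partial_\theta u-X_{G^s_\theta}(u)\big)=0\tag{2}$$
and converge to orbits $x_\pm$ of $G^\pm$ as $s\to\pm\infty$. Put $\mathcal E(u)=\iint|\partial_su|^2$, where integrals in $\theta$ are over $[0,k]$. The energy identity is
$$e(u):=\int u^*\omega+\int G^-(x_-)\,d\theta-\int G^+(x_+)\,d\theta
=\mathcal E(u)+\iint\beta'(s)\,(G^--G^+)(u)\,ds\,d\theta.\tag{3}$$
In particular $e(u)\ge0$. We use the following standard facts.

**(F1)** For nondegenerate $G$ and generic $J$, the free $\Lambda_0$-module $C(G)$ on the orbits of $G$ is a chain complex. Its differential $\partial$ counts Floer trajectories with weight $T^{e(u)}$.

**(F2)** Let $G^-\ge G^+$ be nondegenerate, and suppose all solutions of (2) are regular. Counting isolated solutions with weight $T^{e(u)}$ gives a chain map $\Phi:C(G^-)\to C(G^+)$. For generic $J^s$, all solutions with $\partial_su\not\equiv0$ on $0<s<1$ are regular.

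**(F3)** Each $a\in H^*(M;\Lambda_0)$ acts on $C(G)$ by a chain map $\mu_a$, the quantum cap product. Up to chain homotopies defined over $\Lambda_0$, the action is linear in $a$ and satisfies
$$\mu_1\simeq\mathrm{id},\qquad \mu_a\mu_b\simeq\mu_{a*b},\qquad\mu_a\Phi\simeq\Phi\mu_a .$$
No negative powers of $T$ occur. Indeed, these maps and homotopies count solutions of (2) with incidence conditions, possibly together with holomorphic spheres, and all such configurations have $e\ge0$.

**(F4)** Since $N$ divides $c_1$, the symplectic frame bundle lifts to the $N$-fold cover of $\mathrm{Sp}(2n)$. The isomorphism classes of lifts form a torsor over the finite group $H^1(M;\mathbb Z/N)$. Fix one lift. A lift of $D\phi$ to it grades $C(G)$ by the Conley–Zehnder index in $\mathbb Z/2N$. The maps $\partial$, $\Phi$ and $\mu_b$ have degrees $-1$, $0$ and $-\deg b$.

### 3.2. Long periodic orbits

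We begin the proof of Theorem C. Put
$$w_t(z)=\sum_{j\in\mathbb Z}H(f_t^jz)\in[0,\infty],$$
and let $V\subset\{H=0\}$ be an open neighbourhood of $O$.

Since $H\ge0$, we have $dH=0$ on $\{H=0\}$, and so $f_t=f$ there. Hence $O$ is the only $f_t$-orbit in $\{H=0\}$, and every other orbit meets $M\setminus V$.

If $w_t(z)<\infty$, then both limit sets of $z$ are invariant subsets of $\{H=0\}$, so they equal $O$. If also $z\notin O$, then $z$ is homoclinic. Therefore
$$m(t)=\min_{z\in M\setminus V}w_t(z).$$
The function $w_t(z)$ is lower semicontinuous in $(t,z)$, so the set $\{m>W\}$ is open.

Suppose that this set has measure greater than $3E/W$. It then contains a finite union $I$ of compact intervals with
$$W|I|/3>E.\tag{4}$$
The partial sums of $w_t(z)$ are continuous and nondecreasing. By compactness, there is $l$ such that $\sum_{|j|\le l}H(f_t^jz)>W$ on $I\times(M\setminus V)$. Consequently, for every $k\ge2l+1$,
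$$\sum_{j=0}^{k-1}H(f_t^jy)>W\qquad\text{whenever }t\in I,\ f_t^k(y)=y,\ y\notin O.\tag{5}$$

By the finiteness in (F4), some power $g=f^{k_0}$ fixes $O$ pointwise and admits a lift of $Dg$. Choose $k\ge2l+1$ divisible by $2Nk_0$. Put $\phi=f^k$, with the iterated lift. The Conley–Zehnder index of a hyperbolic fixed point is homogeneous under iteration. Hence
$$\text{every point of }O\text{ has degree }0\in\mathbb Z/2N.\tag{6}$$
The integer $k$ is fixed from now on.

Define
$$K_\theta=\rho(\theta-j)\,H\circ f^j\quad(j\le\theta\le j+1,\ j\in\mathbb Z),\qquad\kappa(x)=\int_0^kK_\theta(x(\theta))\,d\theta .$$
The flow of $tK$ from time $j$ to time $j+1$ is $f^{-j}h_tf^j$. So its time-$j$ map is $f^{-j}f_t^j$. Thus the orbits $x$ of $tK$ correspond to the fixed points $y$ of $f_t^k$, and $\kappa(x)$ is the sum in (5).

We use Hamiltonians of the form $(t+\eta)K$, where $\eta$ is a smooth function with $\eta_{\theta+k}=\eta_\theta\circ\phi$. They have two properties.

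**(i)** The points of $O$ are nondegenerate constant orbits. They have a $C^0$-neighbourhood, independent of $t$ and $\eta$, that contains no other orbit. This holds because $K_\theta$ vanishes near $O$ for $0\le\theta\le k$, and $O$ is hyperbolic.

**(ii)** An orbit $x$ with $\kappa(x)=0$ belongs to $O$. Indeed, $K$ and $dK$ vanish along $x$. So $x$ is constant, and $H(f^jx)=0$ for all $j$.

By (ii), every orbit outside $O$ meets the open set $\{K>0\}$, where varying $\eta$ gives arbitrary local perturbations of the Hamiltonian. The usual transversality argument therefore shows that $(t+\eta)K$ is nondegenerate for generic $\eta$.

### 3.3. Solutions of small energy

Fix a compatible almost complex structure $J=(J_\theta)$.

**Lemma 3.** *There is $\varepsilon>0$ with the following property. Let $t\in I$ and $G^\pm=(t+\eta^\pm)K$. Assume that $\eta^\pm$ and $J^s-J$ are sufficiently $C^\infty$-small, with bounds independent of $t$. If $u$ solves (2), $\mathcal E(u)<\varepsilon$ and $x_-\notin O$, then $\kappa(u(s,\cdot))>W$ for all $s$.*

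*Proof.* Otherwise there are counterexamples $u_\nu$ with $\mathcal E(u_\nu)\to0$, whose data converge to $(tK,J)$ for some $t\in I$. Let $\mathcal P$ be the compact set of orbits of $tK$.

Since the energies tend to zero, no bubbling occurs. So for any sequence $s_\nu$, a subsequence of $u_\nu(s_\nu+\cdot,\cdot)$ converges in $C^\infty_{\rm loc}$ to a solution of zero energy, that is, to an element of $\mathcal P$. Hence
$$\sup_s\ \mathrm{dist}_{C^0}\big(u_\nu(s,\cdot),\mathcal P\big)\to0 .$$

By (i), the set $\mathcal P\setminus O$ is compact and at positive distance from $O$. Also by (i), the negative ends of the $u_\nu$ stay away from $O$. Since $\mathbb R$ is connected, all the loops $u_\nu(s,\cdot)$ therefore approach $\mathcal P\setminus O$, uniformly in $s$. By (5), we have $\kappa>W$ on a neighbourhood of $\mathcal P\setminus O$. This is a contradiction. ∎

### 3.4. A chain of continuation maps

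By (4), we can choose $\alpha\in(0,1)$ with
$$L:=\alpha W|I|/3>E .$$
Choose points $t_0>t_1>\dots>t_\nu$ in $I$. Include the endpoints of all components of $I$, and two points that cut $I$ into three parts of equal measure. Put $\delta_i=t_i-t_{i+1}$, and call the step $i$ *short* if $[t_{i+1},t_i]\subset I$. We take the short steps so small that $W\delta_i<\varepsilon$ and the constant function $\delta_i$ is small in the sense of Lemma 3.

Next choose nondegenerate Hamiltonians $G_i=(t_i+\eta_i)K$. We take the $\eta_i$ so small that Lemma 3 applies to each short step, and that
$$G_i-G_{i+1}\ge\alpha\delta_iK\qquad\text{for every }i.\tag{7}$$
Each $G_i$ has finitely many orbits, and those outside $O$ meet $\{K>0\}$. So, choosing the $\eta_i$ successively, we can also arrange that $G_i$ and $G_{i+1}$ have no common orbit outside $O$.

Finally, choose all almost complex structures generic and close to $J$. We claim that all continuation solutions are then regular. By (F2), we need only consider a solution that is independent of $s$ on $0<s<1$. There it is a common orbit of $G_i$ and $G_{i+1}$. By unique continuation it is a constant solution at a point of $O$. When $J^s=J$, the linearized operator at such a solution is translation invariant with nondegenerate asymptotics, hence invertible. It remains invertible for $J^s$ close to $J$.

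We obtain chain maps $\Phi_i:C(G_i)\to C(G_{i+1})$. Let $\mathfrak m$ be the maximal ideal of $\Lambda_0$.

**Lemma 4.**

(a) *For every $p\in O$ and every $i$, we have $\Phi_i(p)\equiv p \pmod{\mathfrak m}$.*

(b) *If the step $i$ is short and $\xi$ is a chain of nonzero degree, then $\Phi_i(\xi)$ is divisible by $T^{\alpha W\delta_i}$.*

*Proof.* By (3) and (7), every solution counted by $\Phi_i$ satisfies
$$e(u)\ge\mathcal E(u)+\alpha\delta_i\int\beta'(s)\,\kappa(u(s,\cdot))\,ds.\tag{8}$$
If $e(u)=0$, then $u$ is independent of $s$ and $\kappa=0$. By (ii), it is constant at a point of $O$. Conversely, each such constant solution is counted once. This proves (a).

By (6), a generator $x_-$ of nonzero degree is not in $O$. Consider a solution starting at $x_-$. By Lemma 3, either $\mathcal E(u)\ge\varepsilon>W\delta_i$, or $\kappa(u(s,\cdot))>W$ for all $s$. In both cases (8) gives $e(u)\ge\alpha W\delta_i$. This proves (b). ∎

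### 3.5. End of the proof of Theorem C

Compose the $\Phi_i$ in three consecutive blocks, corresponding to the three equal parts of $I$:
$$C^{(0)}\xrightarrow{\ \Psi_1\ }C^{(1)}\xrightarrow{\ \Psi_2\ }C^{(2)}\xrightarrow{\ \Psi_3\ }C^{(3)} .$$
Every $\Phi_i$ preserves degree and is defined over $\Lambda_0$. The short steps in each block have total length $|I|/3$. So Lemma 4(b) gives
$$\Psi_j(\xi)\text{ is divisible by }T^L\text{ whenever }\deg\xi\ne0\text{ in }\mathbb Z/2N.\tag{9}$$

By (F3) and (1),
$$\sum_i\mu_{a_i}\Psi_2\,\mu_{b_i}\simeq\Psi_2\sum_i\mu_{a_i*b_i}\simeq T^E\Psi_2 .$$
Thus there is a $\Lambda_0$-linear map $\mathcal H:C^{(1)}\to C^{(2)}$ with
$$T^E\Psi_2=\sum_i\mu_{a_i}\Psi_2\,\mu_{b_i}+\partial\mathcal H+\mathcal H\partial .$$
Taking homogeneous components, we may assume that $\deg a_i+\deg b_i=0$ and $\deg\mathcal H=1$ in $\mathbb Z/2N$.

Let $p\in O$. Apply this identity to $\Psi_1p$, and then apply $\Psi_3$. Since $\Psi_1$ and $\Psi_3$ are chain maps, we get
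$$T^E\,\Psi_3\Psi_2\Psi_1p=\sum_i\Psi_3\,\mu_{a_i}\Psi_2\big(\mu_{b_i}\Psi_1p\big)+\partial\,\Psi_3\big(\mathcal H\Psi_1p\big)+\Psi_3\mathcal H\,\Psi_1\big(\partial p\big).$$
The chains in parentheses have degrees $-j_i$, $1$ and $-1$. All of these are nonzero in $\mathbb Z/2N$. By (9), the right side is divisible by $T^L$.

By Lemma 4(a), the coefficient of $p$ on the left side is $T^E$ times a unit of $\Lambda_0$. Since $L>E$, this is a contradiction. Hence $\mathrm{Leb}\{m>W\}\le3E/W$. Letting $W\to\infty$ shows that $m(t)<\infty$ for almost every $t$. ∎

### 3.6. Proofs of Theorem A and Corollary B

The pairs $(f,p)\in\widetilde{\mathcal X}$ for which $p$ has a transverse homoclinic point form an open set. By Lemma 1, it suffices to show that this set is dense.

We may assume that $f$ is smooth. The orbit $O$ of $p$ is the only orbit contained in a small closed neighbourhood of $O$. Choose $H\ge0$ whose zero set is that neighbourhood. By Theorem C, the map $f\circ h_t$ has a homoclinic point of $O$ for some arbitrarily small $t$. By Lemma 2, a further small perturbation gives a transverse homoclinic point of $p$. This proves Theorem A.

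Under (Q), the minimal Chern number of $M$ is greater than one. For such manifolds, the Hamiltonian diffeomorphisms with a hyperbolic periodic point are $C^\infty$-dense [CGG, §4.2]. By the preceding paragraph, those with a transverse homoclinic point form an open and dense set. They have positive entropy by the Birkhoff–Smale theorem. This proves Corollary B. ∎

## 4. Density on surfaces

This section is independent of §3.

### 4.1. Generic properties

For every $1\le r\le\infty$, a generic $f\in\mathrm{Symp}^r(S)$ has the following properties.

* **(S1)** Stable and unstable manifolds of hyperbolic periodic points are transverse [R1].
* **(S2)** Every hyperbolic periodic point has a homoclinic point [LS, Theorem 1].
* **(S3)** The four branches of each hyperbolic periodic point have the same closure. This is Mather's theorem [Ma], as extended in [KLN]; see [LS, §2.2].

**Lemma 5.** *Assume (S1)–(S3), and let $p$ be a hyperbolic periodic point. Every branch of $p$ contains a homoclinic point of $p$. There are arbitrarily small closed rectangles $R$ with $p\in\operatorname{int}R$, having two sides in $W^s(p)$ and two sides in $W^u(p)$.*

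*Proof.* Some unstable branch $u^+$ meets some stable branch $s^+$ transversally. By the inclination lemma, the sector between them contains a small rectangle with corner $p$ and sides in $u^+\cup s^+\cup\{p\}$, whose interior meets $u^+$.

By (S3), each of the other two branches enters this rectangle. It starts outside, so it meets the boundary, necessarily at a homoclinic point. These intersections are transverse by (S1). The inclination lemma, applied on all four branches, now gives $R$. ∎

The next lemma is a variant of Xia's recurrence lemma [X3, §3].

**Lemma 6.** *For generic $f\in\mathrm{Symp}^\infty(S)$ and every hyperbolic periodic point $p$, the points of $W^u(p)\setminus\{p\}$ whose forward orbit accumulates at $p$ are dense in $W^u(p)$.*

*Proof.* Parametrize $W^u(p)$ by signed arclength from $p$. Locally in $(f,p)$ this can be done continuously. Fix $\epsilon>0$ and an open interval $A\not\ni0$ with rational endpoints. Consider the condition that some point with parameter in $A$ has a forward iterate in the open ball $B_\epsilon(p)$. This condition is open. We show that it is dense.

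Take $q$ with parameter in $A$, and $i\geq1$ with $f^{-i}(q)\in B_\epsilon(p)$. Choose a disc $B$ around $q$ so small that:

* $f^{-i}(B)\subset B_\epsilon(p)$;
* $f^j(B)\cap B=\emptyset$ for $1\le j\le i$;
* $B$ misses all negative iterates of the unstable arc $[p,q]$.

By Poincaré recurrence, there are points $q'\in B$ arbitrarily close to $q$ that return to $B$. The first return time $n$ of such a point exceeds $i$. Take an area-preserving $h$, supported in $B$ and $C^\infty$-close to the identity, with $h(q)=q'$. The arc $[p,q]$ is still an unstable arc for $f\circ h$, and
$$(f\circ h)^{n-i}(q)=f^{n-i}(q')\in B_\epsilon(p).$$
This proves density.

As in Lemma 1, a generic $f$ satisfies the condition for all $p$, all $A$ and all rational $\epsilon$. Baire's theorem in the parameter line finishes the proof. ∎

### 4.2. A spectral invariant

We use the Lagrangian spectral invariant $\ell=\ell_+$ of the zero section of $T^*S^1$; see [Vi] and [MVZ, §2]. It is a real function on the group of compactly supported Hamiltonian diffeomorphisms, with the following properties.

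* **(L1)** $\ell(\varphi\psi)\le\ell(\varphi)+\ell(\psi)$.
* **(L2)** If $F_t$ and $G_t$ generate $\varphi$ and $\psi$, then $\ell(\varphi)-\ell(\psi)\le\int\max(F_t-G_t)\,dt$.
* **(L3)** $\ell(\varphi)=0$ if $\varphi$ is generated by a Hamiltonian vanishing on the zero section.
* **(L4)** $\ell(\varphi)>0$ if $\varphi$ is generated by a nonnegative Hamiltonian and does not preserve the zero section.

For (L4), the companion invariant $\ell_-(\varphi)$ is nonnegative by monotonicity. The difference $\ell_+-\ell_-$ is Viterbo's norm of the image of the zero section, and it vanishes only if that image is the zero section.

### 4.3. A local connecting lemma

**Proposition 7.** *Let $f\in\mathrm{Symp}^\infty(S)$ satisfy (S1)–(S3), and let $p$ be a hyperbolic periodic point with orbit $O$. Suppose that the forward orbit of $q\in W^u(p)\setminus W^s(O)$ accumulates at $p$. Then there are arbitrarily small closed discs $U$ around $q$ with the following property.*

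*For every smooth $H\ge0$ supported in $\operatorname{int}U$ with $H(q)>0$, and every $\tau>0$, there is $t\in[0,\tau]$ such that $f_t=f\circ h_t^{-1}$ has a homoclinic point of $O$ in $U$.*

Assuming the contrary, we find regions next to $q$, cut out by the invariant manifolds, whose areas tend to zero. We then bound their areas from below by $\ell(h_\tau)>0$.

*Proof.* **Step 1: a box next to $q$.** Let $d$ be the period of $p$. Take a rectangle $R$ as in Lemma 5, so small that every point whose forward $f^d$-orbit stays in $R$ lies in $W^s(p)$.

The branch containing $q$ carries a homoclinic orbit, and $q$ is not homoclinic. So $q$ lies strictly between two consecutive points $a,b$ of that orbit on the branch. The unstable arc $[a,b]$ contains no other point of the orbit of $q$.

Let $\Gamma^u\subset W^u(O)$ be a union of compact arcs, one through each point of $O$, with $f^{-1}(\Gamma^u)\subset\Gamma^u$. Choose it so large that it contains the unstable sides of $R$, and contains $O\cup[a,b]$ in its interior.

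Take a short unstable arc through a homoclinic point of $p$, containing no point of the orbit of $q$. By the inclination lemma, its forward iterates contain arcs $C^1$-close to a slight extension of $[a,b]$ and disjoint from it. One of these arcs, together with $[a,b]$ and short stable arcs from $a$ and $b$, bounds a thin closed rectangle $Q$. Its bottom is $[a,b]$, its top is unstable, and its lateral sides are stable.

We take $Q$ so thin that $Q\cap\Gamma^u=[a,b]$ and that $Q$ lies in an area-preserving chart $(x,y)$ with
$$q=(0,0),\qquad[a,b]\subset\{y=0\},\qquad Q\setminus[a,b]\subset\{y>0\}.$$

Let $\Gamma^s\subset W^s(O)$ be a finite union of compact arcs with $f(\Gamma^s)\subset\Gamma^s$. Choose it to contain the local stable manifolds of $O$ and the lateral sides of $Q$. Let $U$ be a closed round disc centred at $q$, so small that:

* $U\cap\{y>0\}\subset\operatorname{int}Q$, and the diameter $\Delta=U\cap\{y=0\}$ lies in $(a,b)$;
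* $U\cap\Gamma^s=\emptyset$;
* $U$ misses all negative iterates of the top and the bottom of $Q$.

The last condition can be met because these iterates avoid $q$ and converge to $O$. It follows that, for every $t$, the top and bottom of $Q$ lie in $W^u(O,f_t)$, and $\Gamma^s\subset W^s(O,f_t)$.

Suppose that no $f_t$ with $0\le t\le\tau$ has a homoclinic point of $O$ in $U$. These maps agree outside $U$. So they all have the same set $Z$ of homoclinic points of $O$, and $Z$ is $f$-invariant and disjoint from $U$.

The function $H$ is not constant on $\Delta$. After decreasing $\tau$, we may therefore assume that $h_\tau$ does not preserve $\{y=0\}$.

**Step 2: regions of small area.** Every branch of $W^s(O,f)$ contains points of $\Gamma^u$ arbitrarily far from $O$ along the branch, namely negative iterates of homoclinic points. So the components of $W^s(O,f)\cap\operatorname{int}Q$, in the topology of the stable curves, are bounded open arcs. Denote their closures by $\sigma_1,\sigma_2,\dots$

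The endpoints of each $\sigma_i$ lie on the top or bottom of $Q$, hence in $Z$. By (S1), the $\sigma_i$ are disjoint, and each compact stable arc meets only finitely many of them. None of them meets $\Delta$.

Let $D_n$ be the component of $\operatorname{int}Q\setminus(\sigma_1\cup\dots\cup\sigma_n)$ adjacent to $\Delta$. These sets form a decreasing sequence of Jordan domains. (If there are finitely many $\sigma_i$, the sequence is eventually constant.) We claim that
$$\operatorname{area}(D_n)\to0.\tag{10}$$

Suppose instead that $D_\infty=\bigcap_nD_n$ has positive area. For $j\ge0$, the boundary of $f^{-j}(R)$ lies in the union of $\Gamma^u$ and two compact stable arcs. So for large $n$ it misses the connected set $D_n$. Thus $f^j(D_n)$ is either contained in $R$ or disjoint from $R$. Let $\mathcal A$ be the set of $j\ge0$ for which the first alternative holds for large $n$. Then, for every $z\in D_\infty$,
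$$f^j(z)\in R\iff j\in\mathcal A .$$

By Poincaré recurrence for $f^d$, there are $z\in D_\infty$ and $m\ge1$ with $f^{md}(z)\in D_\infty$. Hence $j\in\mathcal A$ if and only if $j+md\in\mathcal A$.

Since $q\in\overline{D_n}$ for all $n$, we have $j\in\mathcal A$ whenever $f^j(q)\in\operatorname{int}R$. The forward orbit of $q$ accumulates at $p$. So there is $j$ with $j,j+d,\dots,j+md\in\mathcal A$. By periodicity, $j+id\in\mathcal A$ for all $i\ge0$. The choice of $R$ now gives $f^j(D_\infty)\subset W^s(p)$, which has area zero. This contradiction proves (10).

**Step 3: the motion of the stable arcs.** Fix $n$. Choose $k\ge1$ with $f^k(\sigma_i)\subset\Gamma^s$ for all $i\le n$, and put $\psi_t=f_t^{-k}\circ f^k$. Then $\psi_t(\sigma_i)\subset W^s(O,f_t)$. Differentiating $f_t^{-k}=(h_t\circ f^{-1})^k$ shows that the isotopy $\psi_t$ is generated by
$$F_t=\sum_{j=0}^{k-1}H\circ f_t^j\ \ge\ H.\tag{11}$$

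If the forward $f$-orbit of a point avoids $U$, then $F_t=0$ and $\psi_t=\mathrm{id}$ on a neighbourhood of that point independent of $t$. This applies to the points of $Z$ and to the lateral sides of $Q$.

It follows that, for $0\le t\le\tau$, the interior of the arc $\psi_t(\sigma_i)$ stays in $\operatorname{int}Q$. Indeed, suppose that $z\in\sigma_i$ and $\psi_t(z)\in\partial Q$. Then $\psi_t(z)$ lies on a lateral side or in $Z$, so it is fixed by $\psi_t$. Hence $z=\psi_t(z)$ is an endpoint of $\sigma_i$.

In particular, the compact set swept out by $\sigma_1,\dots,\sigma_n$ lies in $Q$ and misses $\Delta$. For some $\delta>0$ it therefore misses
$$U_\delta=U\cap\{y\le\delta\}.$$

Remove from each $\sigma_i$ two short end pieces near which all the $F_t$ vanish. What remains sweeps out a compact subset of $\operatorname{int}Q$. Choose $\chi\in C_c^\infty(\operatorname{int}Q)$, with $0\le\chi\le1$, equal to $1$ near this compact set and near $U\cap\{y\ge\delta\}$.

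Let $\varphi_t$ be the flow of $\chi F_t$. It is supported in $\operatorname{int}Q$ and agrees with $\psi_t$ on $\sigma_1,\dots,\sigma_n$. So $\varphi_t(D_n)$ is the component of $\operatorname{int}Q\setminus\bigcup_{i\le n}\psi_t(\sigma_i)$ adjacent to $\Delta$. In particular,
$$U_\delta\cap\{y>0\}\subset\varphi_t(D_n)\qquad(0\le t\le\tau).\tag{12}$$

Put $P=(1-\chi)H$. This function is supported in $U_\delta$, and by (11),
$$H\le\chi F_t+P .$$
The flow of $\chi F_t+P$ is $\varphi_t\pi_t$, where $\pi_t$ is generated by $P\circ\varphi_t$. By (12), the functions $P\circ\varphi_t$ are all supported in the compact set
$$X=\bigcup_{0\le t\le\tau}\varphi_t^{-1}(U_\delta)\ \subset\ D_n\cup\big(U\cap\{y\le0\}\big).$$

The Hamiltonians $H$, $\chi F_t$ and $P$ are supported in our chart. Regard the chart as a subset of a cylinder $T^*S^1$, independent of $n$, with zero section $\{y=0\}$. Then $\ell(\varphi_\tau)=0$ by (L3). Using (L4), (L2) and (L1) in turn, we get
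$$0<\ell(h_\tau)\le\ell(\varphi_\tau\pi_\tau)\le\ell(\pi_\tau).\tag{13}$$

**Step 4: $\ell(\pi_\tau)\le\operatorname{area}(D_n)$.** Let $\Delta'\subset\partial D_n$ be an open interval of the $x$-axis slightly larger than $\Delta$. The surface with boundary $D_n\cup\Delta'$ is diffeomorphic to $\Delta'\times[0,1)$. By uniqueness of collars, the open set
$$\Omega=D_n\cup\big(\Delta'\times(-\infty,0]\big)\subset T^*S^1$$
has smooth coordinates $(\xi,\zeta)\in\Delta'\times(-\infty,1)$ that agree with $(x,y)$ on $\{y\le0\}$. In these coordinates $D_n=\{\zeta>0\}$ and $\omega=v\,d\xi\wedge d\zeta$, with $v>0$.

Choose $\zeta_0\in(0,1)$ with $X\subset\{\zeta<\zeta_0\}$, and define
$$G(\xi)=\int_{\inf\Delta'}^{\xi}\int_0^{\zeta_0}v(\xi',\zeta)\,d\zeta\,d\xi' .$$
Then $0\le G\le\operatorname{area}(D_n)$. The flow of $G$ runs along the lines $\xi=\text{const}$ with speed $G'(\xi)/v$. So it takes time exactly $1$ to travel between $\zeta=\zeta_0$ and $\zeta=0$. For one choice of sign, the time-one map of $\pm G$ therefore sends $X$ into $\{y<0\}$.

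Multiply $G$ by a cutoff function with values in $[0,1]$, compactly supported in $\Omega$ and equal to $1$ near the set swept out by $X$. We obtain a compactly supported Hamiltonian diffeomorphism $\Theta$ with $\Theta(X)\subset\{y<0\}$. By (L2),
$$\ell(\Theta)+\ell(\Theta^{-1})\le\operatorname{area}(D_n).$$
The map $\Theta\pi_\tau\Theta^{-1}$ is generated by a Hamiltonian supported in $\Theta(X)$. So $\ell(\Theta\pi_\tau\Theta^{-1})=0$ by (L3). Now (L1) gives $\ell(\pi_\tau)\le\operatorname{area}(D_n)$.

Together with (13), this shows that $0<\ell(h_\tau)\le\operatorname{area}(D_n)$ for every $n$. The number $\ell(h_\tau)$ does not depend on $n$, so this contradicts (10). ∎

### 4.4. Proof of Theorem D

Let $V$ belong to a countable basis of open sets of $S$. Let $\mathcal M_V$ be the open set of pairs $(f,p)$ with $W^u(p)\cap V\ne\emptyset$. Let $\mathcal U_V\subset\mathcal M_V$ be the open subset on which $V$ contains a transverse homoclinic point of the orbit $O$ of $p$.

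We claim that $\mathcal U_V$ is dense in $\mathcal M_V$. Approximate a given pair by one for which $f$ is smooth and satisfies (S1)–(S3) and the conclusion of Lemma 6. Choose $q\in W^u(p)\cap V$, with $q\ne p$, whose forward orbit accumulates at $p$. If $q\in W^s(O)$, then $q$ is a transverse homoclinic point by (S1). Otherwise, Proposition 7 and Lemma 2(b) create one in $V$ by an arbitrarily small perturbation. This proves the claim.

Apply Lemma 1 to the open dense sets $\mathcal U_V\cup(\widetilde{\mathcal X}\setminus\overline{\mathcal M_V})$. We find that a generic $f\in\mathrm{Symp}^r(S)$ satisfies (S1)–(S3) and has the following property: for every hyperbolic periodic point $p$, each $q\in W^u(p)$ is a limit of transverse homoclinic points $z_\nu$ of $O$.

It remains to replace $O$ by $p$. After passing to a subsequence, $z_\nu\in W^u(p')\cap W^s(p'')$ for fixed $p',p''\in O$. The closed set $\overline{W^u(p')}$ contains $q$ and is invariant under $f^d$, where $d$ is the period of $p$. So it contains $p$.

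If $p'\ne p$, then $W^u(p')$ enters a small rectangle $R$ around $p$, as in Lemma 5, and so crosses one of its stable sides. Hence $p'\to p$. If $p'=p$, the same relation holds by (S2). By Lemma 2(a), we obtain $p\to p'$ and $p''\to p$.

By the inclination lemma, $W^u(p)$ accumulates in the $C^1$ sense on every compact arc of $W^u(p')$, and $W^s(p)$ does so on every compact arc of $W^s(p'')$. So each $z_\nu$ is a limit of transverse homoclinic points of $p$, and therefore so is $q$.

This shows that $\overline{W^u(p)}$ is contained in the closure of the transverse homoclinic points of $p$. The reverse inclusion is obvious, and $\overline{W^u(p)}=\overline{W^s(p)}$ by (S3). ∎
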